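# Correlated Sampling in Polynomial Time, Efficient Spherical Cubes, and Optimal Randomness Stewards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties hold distributions $P$ and $Q$ at total variation distance $\tau$. Using shared randomness and no communication, each must sample from its own distribution so that the samples usually agree. The optimal disagreement probability is $2\tau/(1+\tau)$, but the classical protocols take time proportional to the size of the domain. We achieve $(1+o(1))\,2\tau/(1+\tau)$ in polynomial time for all $d$-dimensional product distributions. For arbitrary autoregressive distributions we achieve a dimension-free bound in quasipolynomial time.

This yields polynomial-time "spherical cubes" and polynomial-time, sample-optimal replicable mean estimation, answering the main open question of Hopkins, Impagliazzo, Kane, Liu and Ye. We also determine the optimal tradeoff between error and randomness for the stewards of Hoza and Klivans, answering both of their open questions.

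## 1. Introduction

Hoza and Klivans [HK] reuse random bits across adaptive calls to an estimator by rounding each estimate, so that it reveals little about those bits. The underlying problem is to round a noisy high-dimensional vector so that the result barely depends on the noise. The same problem underlies replicable learning and low-area tilings. Optimal roundings can be obtained from correlated sampling, but the known ones take exponential time. We remove this obstacle.

### 1.1 Correlated sampling

A *correlated sampler* maps a distribution $P$ and a random string $r$ to a sample $S(P,r)$ whose law is exactly $P$. Its *disagreement* on $P,Q$ is $\Pr_r[S(P,r)\ne S(Q,r)]$. Throughout, $\tau=\mathrm{TV}(P,Q)$.

The protocols of Broder, Kleinberg–Tardos and Holenstein [Bro, KT, Hol] have disagreement at most $2\tau/(1+\tau)$, which is optimal [Bav+]. On a domain $[q]^d$ they take exponential time. For distributions given by arbitrary sampling circuits there are cryptographic obstacles to efficiency [Bun+]. For product distributions, the known efficient method treats the coordinates separately (see [HLYY, Lemma 2.13]). It loses a factor of order $\sqrt d$ already for $d$ nearly fair coins.

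**Theorem 1.** For $\eta\in(0,1]$ and $d\ge2$, there is a correlated sampler for product distributions on $[q]^d$ with disagreement at most
$$(1+\eta)\,\frac{2\tau}{1+\tau}.$$
Given rational marginals, its expected running time is $\mathrm{poly}(\text{input length})\cdot 2^{O(\sqrt{\log d}/\eta)}$. In particular, the time is polynomial for $\eta=1/\sqrt{\log d}$.

There is no additive error in either the marginals or the disagreement. The method also works without independence.

**Theorem 2.** Suppose arbitrary distributions on $[q]^d$ are given by oracles that return the next-symbol probabilities $P(\cdot\mid z_1,\dots,z_{i-1})$ as $\ell$-bit rationals. There is a correlated sampler with disagreement $O(\tau\log(2/\tau))$ and expected time $\mathrm{poly}(q,\ell)\cdot2^{O(\log^{3/2}d)}$.

### 1.2 Rounding, tilings and replicability

Kindler, O'Donnell, Rao and Wigderson [KORW] constructed a randomized rounding to $\mathbb Z^d$ that separates $x$ and $y$ with probability $O(\|x-y\|_2)$. Its cells are "spherical cubes": they tile space and have surface area $O(\sqrt d)$. Evaluating this rounding takes exponential time. Convex tiles of nearly this area are also known [NR, NS]. Those of [NS] have an efficient approximate optimization oracle, but this does not locate the tile containing a given point.

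**Theorem 3.** There is a random map $R:\mathbb R^d\to\mathbb Z^d$, computable in expected polynomial time on rational inputs, such that for all $x,y\in\mathbb R^d$ and $m\in\mathbb Z^d$,
$$\|R(x)-x\|_\infty<1,\qquad R(x+m)=R(x)+m,\qquad \Pr[R(x)\ne R(y)]=O(\|x-y\|_2).$$
The tile $R^{-1}(0)$ has expected perimeter $O(\sqrt d)$.

An algorithm is *$\rho$-replicable* [ILPS] if two runs with independent samples and the same coins give identical outputs with probability at least $1-\rho$. Hopkins et al. [HIKLY] showed that replicable mean estimation to $\ell_2$ error $\varepsilon$ has sample complexity $\Theta(d^2/(\varepsilon\rho)^2)$. Their best polynomial-time algorithm, based on Micciancio's lattices, uses
$$O\!\left(\frac{d^3}{\varepsilon^2\rho^2}\cdot\frac{\log\log d}{\log d}\right)$$
samples. They proved that closing this gap is equivalent to constructing efficient isoperimetric tilings, and left that as their main open question.

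**Corollary 4.** The mean of a distribution on $\mathbb R^d$ with covariance at most $I$ can be estimated $\rho$-replicably, with failure probability at most $\rho$, in expected polynomial time. It suffices to use $O(d^2/(\varepsilon\rho)^2)$ samples for $\ell_2$ error $\varepsilon$, and $O(d/(\varepsilon\rho)^2)$ samples for $\ell_\infty$ error $\varepsilon$.

### 1.3 Randomness stewards

A function $f:\{0,1\}^n\to\mathbb R^d$ is *$(\varepsilon,\delta)$-concentrated at $\mu$* if $\Pr_X[\|f(X)-\mu\|_\infty>\varepsilon]\le\delta$. In each of $k$ rounds, an *owner* adaptively chooses such a pair $(f_i,\mu_i)$. The *steward* evaluates $f_i$ at one point, hidden from the owner, and answers $Y_i\in\mathbb R^d$. It is an *$(\varepsilon',\delta')$-steward* if, for every owner,
$$\Pr\big[\max_i\|Y_i-\mu_i\|_\infty>\varepsilon'\big]\le\delta'.$$

For error $O(C\varepsilon)$ with $2\le C\le d$, and failure probability $k\delta+0.1$, Hoza and Klivans use $n+O(k\,(d/C)\log C)$ random bits. Deterministic rounding to a short list cannot improve the rate $d/C$ [VDPRV]. The known lower bound is $n+\Omega(k)-\log(\delta'/\delta)$ [HK]. We show that the correct rate per round is
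$$\Phi=\frac d{C^2}+\log(d+1).$$

**Theorem 5.** Let $C\ge2$.

**(a)** For every $\gamma\in(0,1)$ there is a $(C\varepsilon,k\delta+\gamma)$-steward that uses
$$n+O\big(k\,(d/C^2+\log(d+1)\log(2/\gamma))\big)$$
random bits. It runs in time $\mathrm{poly}(n,k,d,1/\gamma)$, apart from arithmetic on the responses, given a public table of $\mathrm{poly}(d/\gamma)$ bits that depends only on $d,C,\gamma$. A uniformly random table works for all owners with probability at least $1-\gamma$.

**(b)** If $\delta\ge2^{-n}$ and $\delta'<1/5$, every $(C\varepsilon,\delta')$-steward uses at least
$$n-\log(\delta'/\delta)-3+\Omega\big((k-1)\min\{\Phi,\log(\delta2^n)\}\big)$$
random bits.

For example, let $\delta=1/(100k)$ and $\delta'=k\delta+0.1$, with $k$ above an absolute constant and $n\ge\Phi+\log(100k)$. Then the optimal randomness complexity is $n+\Theta(k\Phi)$. Some condition on $n$ is needed, since $nk$ bits always suffice.

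This answers both questions in [HK]. The term $k\log(d+1)$ is necessary, and it cannot be achieved with error $O(\varepsilon)$. The least error achievable with $n+O(k\log d)$ bits is $\Theta(\varepsilon\sqrt{d/\log d})$.

### 1.4 Method

Place the coordinates at the leaves of a binary tree. At each internal node, attach to the sample a *tag*: a noisy value of the log-probability of everything below that node, including lower tags. We prove two facts.

1. The tags barely increase total variation distance.
2. A tagged string declares an upper bound on its own probability. It can therefore be subsampled at a suitable rate by a rule that does not depend on $P$. The survivors can be listed bottom-up, and the lists stay short.

Several ingredients have precedents. Randomly shifted rounding appears in [SZ], and smooth noise in [KORW]. Adding noise at tree nodes resembles private continual counting [DNPR], and merging filtered lists resembles Wagner's algorithm [Wag]. We also use isolation [VV]. Hashing was used for correlated sampling in [Bun+].

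Logarithms are base 2. By padding, assume $d=2^L\ge2$. We identify a node $v$ of the complete binary tree with its set of leaves, and write $v_0,v_1$ for its children.

## 2. Tags

### 2.1 Construction

Let $B$ be the density of a sum of five independent uniform variables on $[0,1]$. It is a $C^1$ piecewise polynomial, at most 1, and positive exactly on $(0,5)$. It equals $x^4/24$ on $[0,1]$ and is symmetric about $5/2$. Hence $|B'|=O(B^{3/4})$.

For an integer $\sigma\ge1$, let $h(x)=B(x/\sigma)/\sigma$. There is an absolute constant $c_0$ such that, for every real $x$,
$$\sum_t h(t+x)=1,\qquad \sum_t h'(t+x)=0,\qquad \sum_t\frac{h'(t+x)^4}{h(t+x)^3}\le\Big(\frac{c_0}{2\sigma}\Big)^4. \tag{1}$$
The sums run over integers $t$ with $h(t+x)>0$. The first identity holds for the uniform density on $[0,\sigma)$ and is preserved by convolution. The second is its derivative. The third sum has at most $5\sigma$ terms, each $O(\sigma^{-5})$.

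Put $\alpha=c_0/\sigma$. For tags we always choose $\sigma$ large enough that $\alpha\sqrt L\le1$.

Let $\operatorname{lg}$ be the function that equals $\log$ at powers of two and is linear between them. (This keeps the arithmetic rational.) Its one-sided derivatives satisfy $p\operatorname{lg}'(p)\in[1,2]$. For $p\in(0,1]$, define a distribution on the integers by $\kappa(t\mid p)=h(t+\operatorname{lg}p)$, and set $\kappa(t\mid0)=0$. Then
$$\kappa(t\mid p)\le1/\sigma,\qquad\quad \kappa(t\mid p)>0\iff2^{-t}<p<2^{5\sigma-t}. \tag{2}$$

A *record* at a leaf is a symbol. A record at an internal node $v$ is a triple $c=(a,b,t)$, where $a,b$ are records at $v_0,v_1$ and $t$ is an integer tag. For $P=P_1\times\dots\times P_d$, define distributions on records by $\tilde P_i=P_i$ at the leaves and
$$\tilde P_v(a,b,t)=p\,\kappa(t\mid p),\qquad\text{where } p=\tilde P_{v_0}(a)\,\tilde P_{v_1}(b).$$
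Write $\tilde P$ for the distribution at the root. Its symbols have law $P$. Write $c_v$ for the part of a root record $c$ at $v$, and put $\tilde\tau=\mathrm{TV}(\tilde P,\tilde Q)$.

**Scores.** Suppose the leaf probabilities are Lipschitz functions of a parameter $\theta$. Each $\kappa(t\mid\cdot)$ is Lipschitz on $[0,1]$, so each $\tilde P_v(c)$ is Lipschitz in $\theta$. At almost every $\theta$ all these functions are differentiable, with derivative zero wherever they vanish. Elsewhere, define $S_v=\frac{d}{d\theta}\ln\tilde P_v(c)$. The chain rule for right derivatives and (1) give
$$S_v=(S_{v_0}+S_{v_1})(1+\xi_v),\qquad \mathbb E[\xi_v\mid a,b]=0,\qquad \mathbb E[\xi_v^4\mid a,b]\le\alpha^4. \tag{3}$$
Here $\xi_v$ is $(h'/h)(t+\operatorname{lg}p)$ times a factor in $[1,2]$ that does not depend on $t$. The expectations are over $t\sim\kappa(\cdot\mid p)$.

### 2.2 Tags barely increase distance

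Fix a string $z$ with $P(z),Q(z)>0$. Let $T_P(z)$ be the conditional law of all tags given $z$. It depends only on the numbers $P_i(z_i)$. Put
$$\Delta_i=\ln\frac{Q_i(z_i)}{P_i(z_i)},\qquad \Delta_I=\sum_{i\in I}\Delta_i\quad\text{for } I\subseteq[d].$$
Let $u_i$ be the unit vector, indexed by internal nodes, that equals $L^{-1/2}$ on the ancestors of leaf $i$ and 0 elsewhere.

**Lemma 6.** $\mathrm{TV}(T_P(z),T_Q(z))\le\alpha\sqrt L\,\big\|\sum_i\Delta_iu_i\big\|_2$.

*Proof.* Generate the tags using the leaf values $P_i(z_i)e^{\theta\Delta_i}$, for $0\le\theta\le1$. Then $S_i=\Delta_i$ at the leaves, and tags in disjoint subtrees are independent. By (3), $\mathbb ES_v=\Delta_v$ and
$$\operatorname{Var}S_v\le(1+\alpha^2)(\operatorname{Var}S_{v_0}+\operatorname{Var}S_{v_1})+\alpha^2\Delta_v^2.$$
Therefore
$$\operatorname{Var}S_{\rm root}\le\alpha^2(1+\alpha^2)^L\sum_{v\text{ internal}}\Delta_v^2\le4\alpha^2L\,\Big\|\sum_i\Delta_iu_i\Big\|_2^2.$$
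The probability of a tag vector is the value at the root divided by the product of the leaf values. Its logarithmic derivative is thus $S_{\rm root}-\Delta_{\rm root}$. So the distance is at most $\frac12\int_0^1\mathbb E|S_{\rm root}-\Delta_{\rm root}|\,d\theta$, and Cauchy–Schwarz finishes the proof. ∎

Coupling first the symbols and then the tags gives
$$\tilde\tau\le\tau+\sum_z\min\{P(z),Q(z)\}\cdot\min\Big\{1,\ \alpha\sqrt L\,\Big\|\sum_i\Delta_i(z)u_i\Big\|_2\Big\}. \tag{4}$$

**Lemma 7.** For product distributions, $\tilde\tau\le(1+8\alpha\sqrt L)\,\tau$.

*Proof.* Let $P_I,Q_I$ be the marginals on $I$, so that $\Delta_I=\ln(Q_I/P_I)$. Since $\min\{x,y\}\,|\ln(x/y)|\le|x-y|$,
$$\sum_z\min\{P(z),Q(z)\}\,|\Delta_I|\le\sum_{z_I}\min\{P_I(z_I),Q_I(z_I)\}\,|\Delta_I|\le\|P_I-Q_I\|_1\le2\tau.$$
Let $M_{zi}=\min\{P(z),Q(z)\}\,\Delta_i(z)$. For any signs $s_i=\pm1$, splitting the coordinates by sign gives $\sum_z|\sum_iM_{zi}s_i|\le4\tau$.

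Grothendieck's inequality, whose constant is less than 2 [Kri], states that for any real matrix and any unit vectors,
$$\sum_z\Big\|\sum_iM_{zi}u_i\Big\|_2\le2\max_{s\in\{\pm1\}^d}\sum_z\Big|\sum_iM_{zi}s_i\Big|.$$
The left side is therefore at most $8\tau$. Substitute this into (4). ∎

## 3. The sampler

### 3.1 Subsampling records

We use hash functions $H(x)=Mx+e$ over $\mathbb F_2$. Inputs are encoded as finitely supported bit vectors, and $M,e$ are infinite random arrays read lazily. Outputs are interpreted as numbers in $[0,1]$. Values at distinct inputs are uniform and pairwise independent. To condition on $H(x_0)=u$, use $H(x)=M(x-x_0)+u$.

Let $K$ be the least power of two such that $\omega:=2^{5\sigma}/K\le1/(2d)$. Define $\pi(c)=1$ for leaf records, and
$$\pi(a,b,t)=\min\{\pi(a)\pi(b),\ K2^{-t}\}.$$
Draw an independent hash function $H_v$ for each internal node. All leaf records are *alive*. A record $c=(a,b,t)$ at $v$ is alive if $a$ and $b$ are alive and $c$ passes the test
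$$H_v(c)<\frac{\pi(c)}{\pi(a)\pi(b)}.$$
Thus $\Pr[c\text{ alive}]=\pi(c)$, and **being alive does not depend on $P$**.

Give $c$ the weight $w_P(c)=\tilde P_v(c)/\pi(c)$. If the threshold in its test is less than 1, then $w_P(c)\le\omega$ by (2). Otherwise $w_P(c)\le w_P(a)w_P(b)$. In particular, all weights are at most 1.

Let $\mathcal L_v$ be the list of alive records of positive weight at $v$. Let $Z_v$ be their total weight, and put $Z=Z_{\rm root}$.

**Lemma 8.**
(a) $\mathbb E|\mathcal L_v|\le2K$ at every internal node.
(b) Specify at most one record at each node, and let $E$ be the event that all specified records pass their tests. Then $\mathbb E[Z\mid E]\le2$.

*Proof.* (a) With $p=\tilde P_{v_0}(a)\tilde P_{v_1}(b)$, (2) gives
$$\mathbb E|\mathcal L_v|\le\sum_{a,b}\ \sum_{t:\,2^{-t}<p}K2^{-t}\le2K\sum_{a,b}p=2K.$$

(b) Without conditioning, a pair of alive records $a,b$ contributes expected weight $w_P(a)w_P(b)$ to $Z_v$. Given $E$, the hash functions at different nodes remain independent. By pairwise independence, only the specified record at $v$ can have its passing probability changed. If it does change, that record has weight at most $\omega$. Hence
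$$\mathbb E[Z_v\mid E]\le\mathbb E[Z_{v_0}\mid E]\;\mathbb E[Z_{v_1}\mid E]+\omega.$$
By induction, $\mathbb E[Z_v\mid E]\le(1+\omega)^{|v|-1}\le2$. ∎

Fix $0<\nu\le1/4$, draw one more independent hash function $H_*$, and let
$$A_P=\{c\in\mathcal L_{\rm root}:H_*(c)<\nu\,w_P(c)\}.$$
By pairwise independence and Lemma 8(b), every root record $c$ satisfies
$$\Pr[c\in A_P]=\nu\tilde P(c),\qquad \mathbb E\big[\,|A_P\setminus\{c\}|\ \big|\ c\text{ alive},\ H_*(c)\big]\le2\nu. \tag{5}$$

### 3.2 Proof of Theorem 1

Take $\sigma=\lceil16c_0\sqrt L/\eta\rceil$ and $\nu=\eta/(100d)$. By Lemma 7, $\tilde\tau\le(1+\eta/2)\tau$.

The sampler runs independent rounds until one outputs a record, and returns that record's symbols. In each round, a shared fair coin selects one of two trials. The second serves only to make the marginal exact.

- **Plain trial.** Draw the hash functions. If $A_P=\{c\}$, output $c$.
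- **Planted trial.** Using the weak sampler below, draw $c\sim\tilde P$ and then $u$ uniform on $[0,\nu w_P(c))$. Draw the hash functions conditioned on $c$ being alive and on $H_*(c)=u$. This uses fresh shared randomness and depends on $P$ only through $(c,u)$. If $|A_P|\ge2$ and a shared coin of bias $\nu$ lands heads, output $c$.

**The weak sampler.** Draw the $d$ symbols, the $d-1$ tags, and $u$ one at a time, with fresh shared randomness at each step. For a discrete step with conditional law $P'$, choose the $j$ minimizing $E_j/P'(j)$, where the $E_j$ are independent exponentials. For $u$, take the first term of a shared uniform sequence in $[0,1]$ that is below $\nu w_P(c)$.

These are classical correlated samplers, with disagreement at most $\|P'-Q'\|_1$. For a history having probabilities $p$ and $p'$ under the two laws,
$$\min\{p,p'\}\,\|P'-Q'\|_1\le\|pP'-p'Q'\|_1+|p-p'|.$$
The two laws of $(c,u)$ are at distance exactly $\tilde\tau$. Summing over histories, each of the $2d$ steps causes the first disagreement with probability at most $4\tilde\tau$. So the weak sampler has disagreement at most $8d\tilde\tau$.

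**Marginal.** A plain trial outputs $c$ with probability $\Pr[A_P=\{c\}]$. A planted trial does so with probability
$$\nu\tilde P(c)\Pr\big[|A_P|\ge2\mid c\in A_P\big]=\Pr\big[c\in A_P,\ |A_P|\ge2\big].$$
A round therefore outputs $c$ with probability exactly $\nu\tilde P(c)/2$. So the final record has law $\tilde P$, and the expected number of rounds is $2/\nu$.

**Disagreement.** Say that a round is *split* if the two parties' outcomes differ, counting "no output" as an outcome. A plain trial is split with probability at most $\mathbb E|A_P\triangle A_Q|=2\nu\tilde\tau$.

In a planted trial, the parties draw different pairs $(c,u)$ with probability at most $8d\tilde\tau$. Given their pairs, each outputs with probability at most $2\nu^2$, by (5). This case contributes at most $32d\nu^2\tilde\tau$.

If they draw the same pair, they use the same hash functions. The probability that this happens and $A_P\ne A_Q$ is at most
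$$\begin{aligned}
&\sum_c\tilde P(c)\sum_{c'\ne c}\Pr[c'\text{ alive}\mid c\text{ alive}]\;\nu\,|w_P(c')-w_Q(c')|\\
&\qquad\le\nu\sum_{c'}|\tilde P(c')-\tilde Q(c')|\;\mathbb E[Z\mid c'\text{ alive}]\ \le\ 4\nu\tilde\tau,
\end{aligned}$$
by Bayes' rule and Lemma 8(b). A split also requires heads, so this case contributes at most $4\nu^2\tilde\tau$. Altogether, a round is split with probability at most $\nu\tilde\tau(1+18d\nu)$.

At least one party outputs whenever the trial is plain and $|A_P\cup A_Q|=1$. By (5), this has probability at least
$$\tfrac12\sum_c\nu\max\{\tilde P(c),\tilde Q(c)\}\,(1-4\nu)=\tfrac12\nu(1+\tilde\tau)(1-4\nu).$$
The parties agree unless the first round with an output is split. So the disagreement is at most
$$\frac{2\tilde\tau}{1+\tilde\tau}\cdot\frac{1+18d\nu}{1-4\nu}\le\Big(1+\frac\eta2\Big)\Big(1+\frac\eta4\Big)\frac{2\tau}{1+\tau}\le(1+\eta)\frac{2\tau}{1+\tau}.$$

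**Running time.** Compute $\mathcal L_v$ by trying at most $5\sigma$ tags for each pair in $\mathcal L_{v_0}\times\mathcal L_{v_1}$. In a plain trial the two lists are independent, so the expected number of pairs is at most $\max\{q,2K\}^2$.

In a planted trial, the law of $(H_v)_v$ has density $Z$ relative to its plain law. By Lemma 8(b), this at most doubles the probability that a given pair is alive. Sampling $u$ takes $\sum_c\tilde P(c)/(\nu w_P(c))\le2K/\nu$ draws in expectation.

All weights are rational. Their bit lengths grow by a constant factor per level, plus $O(\log\sigma)$, and so remain polynomial. Comparisons involving random reals are decided by reading bits lazily, in expected polynomial time. Since $K=O(d\,2^{5\sigma})$, the time bound follows. ∎

## 4. Autoregressive distributions: proof of Theorem 2

Take $\sigma=\lceil c_0\sqrt L\rceil$. Now let $K$ be the least power of two with $\omega=2^{5\sigma}/K\le1/(2L)$, so that $K=2^{O(\sqrt L)}$. Append an independent uniform element of $[K]$ to each symbol. This leaves $\tau$ unchanged and makes every weight at most $\omega$. Define the tags as before, with leaf values $P(z_i\mid z_{<i})$.

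**Distance.** Lemma 6 concerns one fixed string. So (4) still holds, with $\Delta_i=\ln\big(Q(z_i\mid z_{<i})/P(z_i\mid z_{<i})\big)$.

Draw $z$ from $(P+Q)/2$, which dominates $\min\{P,Q\}$, and put
$$X_i=\frac{Q(z_{\le i})-P(z_{\le i})}{Q(z_{\le i})+P(z_{\le i})},\qquad D_i=X_i-X_{i-1}.$$
Then $X$ is a martingale with $X_0=0$ and $\mathbb E|X_d|=\tau$. Also $\Delta_i=F(X_i)-F(X_{i-1})$, where $F(x)=\ln\frac{1+x}{1-x}$.

By Doob's inequality, all $|X_i|\le1/2$ except with probability $2\tau$. On $[-1/2,1/2]$ we have $|F'|\le3$ and $|F''|\le4$. So outside the exceptional event, Taylor's theorem gives $\|\sum_i\Delta_iu_i\|_2\le\|G\|_2+2\|G'\|_2^2$, where
$$G=\sum_i\mathbf 1[|X_{i-1}|\le\tfrac12]\,F'(X_{i-1})\,D_iu_i,\qquad G'=(D_1,\dots,D_d).$$

We use Burkholder's weak-type inequality [Bur]: if a Hilbert-space-valued martingale starts at 0 and its increments have norm at most $|D_i|$, then its final norm exceeds $\lambda$ with probability at most $2\,\mathbb E|X_d|/\lambda$. This applies to $G/3$ and to $G'$. Integrating the tail bounds over $0<\lambda<1$ and using (4) gives $\tilde\tau=O(\tau\log(2/\tau))$.

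**Lists.** The *context* $\chi$ of a node consists of all symbols and tags at nodes entirely to its left. In the test at $v$, use $H_v(\chi,c)$ in place of $H_v(c)$. A root record is still alive with probability $\pi(c)$.

To compute $\mathcal L_v(\chi)$, first compute $\mathcal L_{v_0}(\chi)$. For each $a$ in that list, compute $\mathcal L_{v_1}(\chi a)$. Then attach tags and apply the tests. Lemma 8(a) holds in each fixed context, and leaf lists have size at most $qK$. Disjoint subtrees use independent hash functions, so the expected cost is $\mathrm{poly}(q,\ell)\,K^{O(L)}$.

Next we prove Lemma 8(b) for events $E$ that specify some of the tests of a *single* root record. Let $e_j$ be the supremum of $\mathbb E[Z_v(\chi)\mid E]$ over such events, all contexts, and all nodes of height $j$. Then $e_0=1$. For fixed $v$ and $\chi$, we have $\mathbb E[Z_{v_1}(\chi a)\mid E]=1$ for all but at most one $a$, and that $a$ has weight at most $\omega$. As before, the specified test at $v$ adds at most $\omega$. Hence
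$$e_j\le e_{j-1}+\omega(e_{j-1}-1)+\omega=(1+\omega)\,e_{j-1},$$
so $e_L\le2$.

Section 3.2 needs only such events: that a root record is alive, or that a given context and pair are reached. Its analysis therefore applies with $\nu=1/(100d)$, and gives disagreement $O(\tilde\tau)$ in the stated time. ∎

## 5. Spherical cubes

For $x\in\mathbb R^d$, let $P^x$ be the following product distribution on $(\mathbb Z/20\mathbb Z)^d$: choose the integer $j_i$ with probability $B(j_i-x_i)$, and reduce modulo 20. Each point of its support has a unique *lift* $j\in\mathbb Z^d\cap(x+(0,5)^d)$.

Move linearly from $x$ to $y$. By (1) with $\sigma=1$, the leaf scores are independent and satisfy
$$\mathbb ES_i=0,\qquad \mathbb ES_i^4\le(c_0|x_i-y_i|/2)^4. \tag{6}$$
Consequently $\mathrm{TV}(P^x,P^y)\le\frac12\int_0^1\mathbb E|\sum_iS_i|\,d\theta\le\frac{c_0}4\|x-y\|_2$.

*Proof of Theorem 3.* Apply Theorem 1 with $\eta=1$ to $P^{20x}$. (Its probabilistic guarantees hold for real inputs too.) Let $j$ be the lift of the sample, and set $R(x)_i=\lfloor j_i/20+1/2\rfloor$. The error bound and periodicity are immediate.

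If $\|x-y\|_\infty\le1/2$, equal samples have equal lifts, so $\Pr[R(x)\ne R(y)]=O(\|x-y\|_2)$. For more distant points this bound is trivial.

Let $T=R^{-1}(0)$ and let $u$ be a unit vector. Both $T$ and $[0,1)^d$ are fundamental domains for $\mathbb Z^d$, so
$$\mathbb E\operatorname{vol}(T\triangle(T-su))=2\int_{[0,1)^d}\Pr[R(x)\ne R(x+su)]\,dx=O(s).$$
Divide by $s$ and let $s\to0$. By Fatou's lemma, the variation of $\mathbf 1_T$ in direction $u$ has expectation $O(1)$. The perimeter, in the usual distributional sense, is $\Theta(\sqrt d)$ times the average of this variation over unit vectors $u$. ∎

*Proof of Corollary 4.* Let $\hat\mu$ be the empirical mean of $m$ samples, and output $sR(\hat\mu/s)$. Take $s=\varepsilon/(2\sqrt d)$ for $\ell_2$ error and $s=\varepsilon/2$ for $\ell_\infty$ error. Rounding then adds error at most $\varepsilon/2$.

Since $\mathbb E\|\hat\mu-\mu\|_2^2\le d/m$, two runs disagree with probability $O(\sqrt{d/m}/s)$. Also $\Pr[\|\hat\mu-\mu\|_2>\varepsilon/2]\le4d/(m\varepsilon^2)$. Both are at most $\rho$ for a suitable $m=O(d/(s\rho)^2)$. ∎

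## 6. The steward: proof of Theorem 5(a)

By decreasing $C$, we may assume that it is an integer with $2\le C\le2\sqrt d$. This changes $\Phi$ by at most a constant factor. Rescale so that $\varepsilon=12/C$.

Call $x,y\in(C^{-1}\mathbb Z)^d$ *close* if $\|x-y\|_\infty\le12/C$. The steward rounds the response $f_i(X_i)$ down to a point $x$ of this grid, and answers with an integer vector in $x+(0,5)^d$.

For the analysis, round $\mu_i$ down to a grid point $y$. If the response is within $\varepsilon$ of $\mu_i$, then $x$ and $y$ are close. In that case the answer has error at most $5+\varepsilon\le C\varepsilon$. It also lies in $y+(-6,11)^d$, so it is determined by $y$ and its residue modulo 20.

### 6.1 Rounding into a short list

**Lemma 9.** For each integer $U\ge1$ there is an algorithm $\mathrm{Rd}(x,r)$ that outputs a point in the support of $P^x$, using time and random bits $\mathrm{poly}(d,U)$. There are also sets $\Lambda_u(y,r)$ of size $2^{O(\Phi+Lu)}$ such that, for all close $x,y$ and all $1\le u\le U$,
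$$\Pr_r[\mathrm{Rd}(x,r)\notin\Lambda_u(y,r)]\le2^{-u}.$$
The algorithm and the sets depend only on $x$ and $y$ modulo 20.

*Proof.* Put $P=P^x$ and $Q=P^y$. Use Section 3.1 with $\nu=1/4$ and with $\sigma$ a large constant times $L$. Then $K=\mathrm{poly}(d)$.

*The algorithm.* The probability $\tilde P(c)$ is a product of $2d-1$ factors, one for each symbol or tag. Call $c$ *regular* if every factor is at least $2^{-\sigma}$. Irregular records have total probability at most $2d\cdot5\sigma2^{-\sigma}\le1/10$.

Run $O(U)$ plain trials, cutting each off at 100 times the polynomial bound on its expected time. Return the symbols of the first regular record that is output, or $\lfloor x\rfloor+\mathbf 1$ modulo 20 if there is none. By (5), each trial succeeds with probability at least $\frac18-\frac1{40}-\frac1{100}=0.09$. So a given record $c$ is the one returned with probability at most $\nu\tilde P(c)/0.09\le3\tilde P(c)$.

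*Few nodes are bad.* Call $v$ *bad* for $c$ if $\tilde P_v(c_v)>2\tilde Q_v(c_v)$. Let $\beta(c)$ be the number of bad nodes.

Move linearly from $x$ to $y$. Put $\lambda=1+6\alpha^2$ and $m_j=(6c_0/C)^2(2\lambda)^j$, so that $m_j=O(2^j/C^2)$ for $j\le L$. By (3), $\mathbb E[(1+\xi_v)^4\mid a,b]\le1+11\alpha^2\le\lambda^2$. Scores of siblings are independent with mean zero. Induction from (6) therefore gives, at height $j$,
$$\mathbb ES_v^2\le m_j,\qquad \mathbb ES_v^4\le3m_j^2.$$
By Minkowski's integral inequality,
$$\big\|\tilde P_v^{1/4}-\tilde Q_v^{1/4}\big\|_4\le\tfrac14\int_0^1(\mathbb ES_v^4)^{1/4}\,d\theta=O(\sqrt{m_j}).$$
Wherever $v$ is bad, $(\tilde P_v^{1/4}-\tilde Q_v^{1/4})^4\ge(1-2^{-1/4})^4\,\tilde P_v$. So under $\tilde P$, the node $v$ is bad with probability $O(4^j/C^4)$, and
$$\mathbb E\beta\le\sum_{j=0}^L\frac d{2^j}\min\{1,O(4^j/C^4)\}=O(d/C^2).$$
The number $\beta_j$ of bad nodes at height $j$ is a sum of independent indicators, so $\mathbb Ee^{\beta_j}\le e^{2\mathbb E\beta_j}$. Hölder's inequality over the $L+1$ heights, followed by Markov's inequality, gives
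$$\Pr_{\tilde P}[\beta>2\,\mathbb E\beta+(L+1)s]\le e^{-s}. \tag{7}$$

*A predictor that knows only $y$.* Write $t_a$ for the top tag of a record $a$, with $t_a=0$ at leaves. In a regular record, (2) gives $2^{-t_a-\sigma}\le\tilde P_v(a)\le2^{-t_a+5\sigma}$ for every part $a=c_v$. Applying (2) again, every part $(a,b,t)$ satisfies $|t-t_a-t_b|<10\sigma$.

Let $g$ be uniform on the integers in $(-10\sigma,10\sigma]$. Define distributions on records by $\Gamma_i=\frac12Q_i+\frac1{40}$ at the leaves, and
$$\Gamma_v(a,b,t)=\tfrac12\tilde Q_v(a,b,t)+\tfrac12\Gamma_{v_0}(a)\,\Gamma_{v_1}(b)\,g(t-t_a-t_b).$$
For a regular $c$ with $n_v$ bad nodes in the subtree of $v$, we claim
$$\tilde P_v(c_v)\le4\cdot160^{n_v}\,\Gamma_v(c_v).$$
If $v$ is not bad, use the first term of $\Gamma_v$. At a bad leaf, use $\Gamma_v\ge1/40$. At a bad internal node, use the second term, the induction hypothesis, and $\kappa\le1/\sigma=20\,g(t-t_a-t_b)$. This proves the claim.

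A regular root record has $w_P(c)\ge2^{-\sigma}/K$, because $\pi(c)\le K2^{-t_c}$. Define the *mass* of a root record to be $\Gamma_{\rm root}(c)/\pi(c)$. By the claim, a regular record has mass at least $2^{-O(L+\beta(c))}$.

*The lists.* In each trial, the total mass of alive root records has expectation 1. With suitable constants, the following all hold except with probability $2^{-u}$:

- one of the first $O(u)$ trials succeeds;
- the alive root records in these trials have total mass $O(u2^u)$;
- the returned record has $\beta(c)=O(d/C^2+Lu)$, by (7).

The returned record is then among the $2^{O(\Phi+Lu)}$ alive records of largest mass in these trials. Let $\Lambda_u(y,r)$ consist of the symbol strings of those records. Neither mass nor being alive depends on $x$. ∎

### 6.2 Recycling the randomness

**The table.** We use Newman's sampling argument [New]. Put $U=\lceil\log(8d^2/\gamma)\rceil$. Draw $J=\mathrm{poly}(d/\gamma)$ independent seeds $r$, with $J$ a power of two, and store the bits that $\mathrm{Rd}$ can read.

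There are at most $(20C)^{2d}$ close pairs modulo 20. By Chernoff and union bounds, the following holds with probability at least $1-\gamma$. For all close pairs and all $u\le U$, at most a $2^{1-u}$ fraction of the seeds have $\mathrm{Rd}(x,r)\notin\Lambda_u(y,r)$. Fix such a table.

In each round the steward reads a block of $n+\log J$ bits, consisting of a query point and a table index. It answers with the lift of $\mathrm{Rd}(x,r)$.

**States.** It suffices to consider deterministic owners. Let the *state* be the sequence of indices and answers so far, or an absorbing failure state. We enter the failure state if a response is farther than $\varepsilon$ from $\mu_i$. When $k\le d^2$, we also enter it if $\mathrm{Rd}(x,r)\notin\Lambda_U(y,r)$.

Outside the failure state, all answers are accurate. With independent uniform blocks, the failure state is reached with probability at most $k\delta+\gamma/4$.

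Describe each transition by the table index and a prefix-free codeword. The first bit of the codeword indicates failure. If there is no failure, the codeword continues with the least $u$ such that $\mathrm{Rd}(x,r)\in\Lambda_u$, in unary, followed by the position in $\Lambda_u$. Its length is $\ell=O(\Phi+Lu)$. For $u_0\le U$, the probability of a non-failure transition in which $u$ exceeds $u_0$, or does not exist, is at most $2^{1-u_0}$.

We claim that from every state
$$\mathbb E\,2^{\ell/D}\le2^{O(\Phi)/D}, \tag{8}$$
where $D$ is chosen as follows.

- If $k\le d^2$, then $u$ exists unless there is a failure. For a suitable $D=\Theta(L)$, (8) follows from the convergence of $\sum_u2^{u/2}\,2^{2-u}$.
- If $k>d^2$, also allow the answer to be written out modulo 20, and use the shorter description. Then $\ell\le D$ for some $D=O(d)$, and $\mathbb E\ell=O(\Phi)$. Now (8) follows from $2^s\le1+s$ on $[0,1]$.

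Put $\zeta=\gamma/(8k^2)$. Apply (8) over $m$ consecutive rounds and use Markov's inequality. From any starting state, the state after $m$ uniform blocks lies, with probability at least $1-\zeta$, in a fixed *typical set* of size at most $2^{t(m)}$, where
$$t(m)=O\big(m(\Phi+\log J)+D\log(1/\zeta)\big).$$

**The generator.** We adapt the version of the generator of [INW] given in [HK, Section 3], using the following extractor fact from there. For all $s,t,\zeta$ there is a polynomial-time map
$$\mathrm{Ext}:\{0,1\}^s\times\{0,1\}^{O(t+\log(1/\zeta))}\to\{0,1\}^s$$
with this property. If $X,Y$ are independent and uniform, and $V$ is a function of $X$ with at most $2^t$ values, then $(V,\mathrm{Ext}(X,Y))$ is $\zeta$-close to $V$ paired with an independent uniform string.

Let $G_0$ be the identity on one block, and let
$$G_{j+1}(X,Y)=\big(G_j(X),\ G_j(\mathrm{Ext}_j(X,Y))\big),$$
where $\mathrm{Ext}_j$ has parameter $t(2^j)+1$. Let $e_j$ be the largest distance, over starting states, between the states reached using $G_j$ and using $2^j$ uniform blocks.

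The state $V$ reached using $G_j(X)$ is atypical with probability at most $\zeta+e_j$. Merge the atypical values into one and apply the extractor fact. This shows that $(V,\mathrm{Ext}_j(X,Y))$ is within $2\zeta+e_j$ of $V$ paired with a fresh seed. Two independent uses of $G_j$ incur error at most $2e_j$. Hence $e_{j+1}\le3e_j+2\zeta$, and so $e_j\le(3^j-1)\zeta$.

The steward takes its blocks from $G_{\lceil\log k\rceil}$, with the state left unchanged after round $k$. The generator's error is at most $4k^2\zeta=\gamma/2$, so the steward fails with probability at most $k\delta+\gamma$. The seed length is
$$n+O\big(k(\Phi+\log J)+D\log k\,\log(2k/\gamma)\big).$$
We have $\log J=O(L+\log(1/\gamma))$, and either $D=O(L)$ or $D=O(\sqrt k)$. This gives the stated bound. ∎

## 7. The lower bound: proof of Theorem 5(b)

Let the steward use $m$ random bits. Given the functions and answers before round $i$, its seed is uniform on the set $R_i$ of seeds consistent with them. For $z\in R_i$, let $q(z)$ be the next query point. Let $A(z,w)$ be the answer if the response is $w$. Put
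$$\vartheta=\min\{1/d,\ 2e^{-d/(8(C+1)^2)}\}.$$

**Lemma 10.** The owner can choose a random pair $(f,\mu)$, with $\|f(x)-\mu\|_\infty\le\varepsilon$ for all $x$, and then designate some seeds as *good*, so that the following holds. For independent uniform $Z,Z'\in R_i$ with answers $Y,Y'$:

1. $\Pr[\|Y-\mu\|_\infty\le C\varepsilon\text{ and }Z\text{ is not good}]\le\vartheta$.
2. $\Pr[Z,Z'\text{ are good},\ q(Z)\ne q(Z'),\ Y=Y']\le\vartheta$.

*Proof.* We give one strategy for each term of the minimum. The first follows the topological approach of [VDPRV, CMY]. The second is a correlation argument in the style of [DSSUV].

*The bound $1/d$.* For $\mu\in[0,3C\varepsilon]^d$, obtain each $f(x)$ independently by unbiased randomized rounding of the coordinates of $\mu$ to adjacent multiples of $\varepsilon$. Only finitely many answers $y$ can occur, and $p_y(\mu)=\Pr_{f,Z}[Y=y]$ is continuous in $\mu$. Consider the closed sets
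$$F_y=\{\mu:\|y-\mu\|_\infty\le C\varepsilon,\ p_y(\mu)\ge1/d\}.$$
Lebesgue's covering theorem states that if finitely many closed sets cover a $d$-dimensional cube, and none meets two opposite faces, then some point lies in $d+1$ of them. No $F_y$ meets two opposite faces, and no point lies in $d+1$ of the $F_y$. So some $\mu$ is uncovered.

Use this $\mu$, and call a seed good if its answer is within $C\varepsilon$ of $\mu$. Item 1 is trivial. Responses at distinct points are independent, so the probability in item 2 is at most $\sum_{y:\|y-\mu\|_\infty\le C\varepsilon}p_y(\mu)^2\le1/d$.

*The exponential bound.* Choose $\mu$ uniformly from a very large cube. Let $f(x)=\mu+\varepsilon s_x$, with independent uniform $s_x\in\{\pm1\}^d$. Call $Z$ good if
$$\|Y-\mu\|_\infty\le C\varepsilon\quad\text{and}\quad\langle Y-\mu,s_{q(Z)}\rangle\ge\varepsilon d/2.$$
For fixed seeds with $q(Z)\ne q(Z')$, the vector $s_{q(Z')}$ is independent of $(Y,\mu)$. The event in item 2 forces $\|Y-\mu\|_\infty\le C\varepsilon$ and $\langle Y-\mu,s_{q(Z')}\rangle\ge\varepsilon d/2$. By Hoeffding's inequality, its probability is at most $e^{-d/(8C^2)}$.

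For item 1, write $s=s_{q(Z)}$ and $w=\mu+\varepsilon s$. The event forces $\|Y-w\|_\infty\le(C+1)\varepsilon$ and $\langle Y-w,s\rangle<-\varepsilon d/2$. The vector $Y-w$ is a function of $(Z,w)$. As the cube grows, $s$ becomes independent of $(Z,w)$, up to vanishing total variation distance. Hoeffding's inequality bounds the probability by $e^{-d/(8(C+1)^2)}+o(1)$. ∎

The owner plays the strategy of Lemma 10 in rounds $1,\dots,k-1$.

**Heavy seeds.** Put $N=\lfloor\delta2^n\rfloor$. In round $i\le k$, call a seed *heavy* if its query is among the $N$ most popular queries of seeds in $R_i$. Call it *light* otherwise. Then
$$\Pr[\text{the true seed is heavy in round }i]\le\delta'. \tag{9}$$
To see this, let the owner deviate in round $i$. She sets $f=0$ on these $N$ points and $f=\mu$ elsewhere, with $\mu$ far from all the finitely many values $A(z,0)$. This is a legal function, and every heavy seed fails on it.

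**The consistent set shrinks.** Put $\psi=\vartheta+1/N$. If $\psi>10^{-5}$, then $\min\{\Phi,\log(\delta2^n)\}=O(1)$. The theorem then follows from the bound
$$m\ge n-2+(k-1)\log(5/4)-\log(\delta'/\delta),$$
which is proved under the same hypotheses in [HK, Section 7.2]. So assume $\psi\le10^{-5}$.

In a round $i<k$, let $g_y$ be the fraction of seeds in $R_i$ that are good, light, and answer $y$. Each light query has probability at most $1/N$, so Lemma 10 gives $\mathbb E\sum_yg_y^2\le\psi$.

At most $\psi^{-1/2}$ answers are each given by more than a $\psi^{1/2}$ fraction of $R_i$. By Cauchy–Schwarz and Jensen's inequality, the sum of $g_y$ over these answers has expectation at most $\psi^{1/4}$. Add the probabilities that the true seed is heavy, inaccurate, or accurate but not good. This gives
$$\Pr\big[|R_{i+1}|>\psi^{1/2}|R_i|\big]\le2\delta'+\vartheta+\psi^{1/4}\le\tfrac12.$$
By Markov's inequality, with probability at least $1/3$, the set shrinks by the factor $\psi^{1/2}$ in at least a quarter of the first $k-1$ rounds. In that case $|R_k|\le2^m\psi^{(k-1)/8}$.

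**Conclusion.** Given $R_k$, the true seed is heavy in round $k$ with probability at least $\min\{1,N/|R_k|\}$. By (9),
$$\delta'\ge\tfrac13\min\{1,\ N2^{-m}\psi^{-(k-1)/8}\}.$$
Since $\delta'<1/3$ and $N\ge\delta2^{n-1}$,
$$m\ge n-\log(\delta'/\delta)-3+\frac{k-1}8\log\frac1\psi.$$
Finally, $\log(1/\psi)=\Omega(\min\{\Phi,\log(\delta2^n)\})$. ∎

## 8. What remains open

We do not know whether Theorem 2 holds in polynomial time. The table in Theorem 5(a) is sampled rather than explicit, so a fully uniform steward pays a one-time cost of $\mathrm{poly}(d/\gamma)$ bits, independent of $n$ and $k$. For very small $\gamma$, our dependence on $\gamma$ is worse than that of [HK], and the optimal dependence is open.
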